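\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{thmtools, thm-restate}
\usepackage[colorlinks, allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\pk}{\mathit{pk}}
\newcommand{\sk}{\mathit{sk}}
\newcommand{\ct}{\mathit{ct}}

\title{Amplifying Nontrivial Encryption and Oblivious Transfer\\ via Supersimulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

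\begin{abstract}
Suppose that a secret key lets its owner read an encrypted bit only a little better than an eavesdropper can. Is that enough for public-key encryption? Holenstein and Renner (2005) showed that it is when the owner's advantage $\alpha$ and the eavesdropper's advantage $\beta$ satisfy $\alpha^2>\beta$, and that the square is unavoidable in the information-theoretic problem behind their reduction. We show that \emph{any} constants $\alpha>\beta$ yield encryption that is fully secure for infinitely many security parameters. We reach the same conclusion for computational oblivious transfer with constant leakages $p,q$ and constant error $\eps$ whenever $p+q+2\eps<1$, a bound that the reductions of Damg{\aa}rd, Kilian, and Salvail (1999) and Wullschleger (2007) do not meet. Both thresholds are exact, since beyond them the weak primitives exist unconditionally.

Our main tool is the \emph{supersimulator}, recently studied by Dwork and Tankala: an efficient forecast that fools tests larger than itself. An honest party can afford to compute such a forecast, and thereby learns essentially everything about a hidden bit that an efficient attacker in the same position could.
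\end{abstract}

\tableofcontents

\section{Introduction}

The goal of security amplification is to turn a cryptographic primitive that sometimes fails, and sometimes leaks, into one that almost never does either. If the failures and leaks are frequent enough, the weak primitive can be built with no cryptography at all, and amplification is hopeless. Ideally, this would be the only obstacle, and every \emph{nontrivial} weak primitive could be amplified.

In this work, we consider the two basic public-key primitives, encryption and oblivious transfer. For both, a gap between the trivial parameters and the amplifiable ones has remained for about twenty years. We close both gaps for constant parameters, with the qualification that the amplified primitive is secure on an infinite set of security parameters.

\subsection{Background}

We write hidden bits as signs in $\{\pm1\}$. The \emph{advantage} of a guess is its correlation with the truth, that is, twice its success probability minus one.

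An \emph{$(\alpha,\beta)$-scheme} is a public-key encryption scheme for a random sign in which decryption has advantage at least $\alpha$, while efficient eavesdroppers have advantage at most $\beta$. Dwork, Naor, and Reingold \cite{DNR04} asked which such schemes can be made secure, and gave a partial answer. To our knowledge, the best threshold is still the following one.

\begin{theorem}[\cite{HR05}]
\label{thm:hr}
If an $(\alpha,\beta)$-scheme exists for constants with $\alpha^2>\beta$, then secure public-key encryption exists.
\end{theorem}

To see why a square appears, imagine that the receiver sees the sign through symmetric noise, while the eavesdropper sees it exactly with probability $\beta$ and otherwise sees nothing. The receiver then holds on the order of $\alpha^2$ bits of information, and the eavesdropper holds $\beta$ bits. Holenstein and Renner proved that $\alpha^2>\beta$ is necessary for the one-way key agreement problem on which their reduction rests. Thus, even a $(0.9,\,0.85)$-scheme is out of its reach.

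The situation for oblivious transfer (OT) is similar. Here, a sender obtains two signs $x_0,x_1$, and a receiver obtains an index $c\in\{0,1\}$ and a sign $y$ that should equal $x_c$. In a \emph{$(p,q,\eps)$-OT}, the sender can guess $c$ with advantage at most $p$, the receiver can guess $x_{1-c}$ with advantage at most $q$, and $y\neq x_c$ with probability at most $\eps$. Such primitives were introduced by Damg{\aa}rd, Kilian, and Salvail \cite{DKS99}, who observed that they are trivial when $p+q+2\eps\ge1$. Wullschleger \cite{Wul07} corrected the definition and carried amplification over to the computational setting. His reductions handle $\eps=0$ with $p+q<1$, as well as several regions with errors, such as $p+q+2\eps\le0.24$. They do not meet the triviality bound.

\subsection{Results Overview}

Our first result removes the square from Theorem~\ref{thm:hr}. We say that a primitive exists \emph{on} an infinite set $I\subseteq\N$ if its guarantees hold for all large security parameters $\kappa\in I$. Formal definitions appear in Section~\ref{sec:prelim}.

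\begin{restatable}{theorem}{thmbit}
\label{thm:bit}
Let $0\le\beta<\alpha\le1$ be constants. If an $(\alpha,\beta)$-scheme exists on $I$, then secure public-key encryption exists on an infinite subset of $I$.
\end{restatable}

The threshold is exact. Sending the sign in the clear with probability $\alpha$, and sending nothing otherwise, is an $(\alpha,\alpha)$-scheme.

In fact, the message need not be a single bit, need not be uniform, and need only be hard to recover \emph{in full}. In an \emph{$(a,b)$-encapsulation}, the sender generates a string together with its ciphertext. The secret key recovers the string with probability at least $a$, and efficient eavesdroppers recover it with probability at most $b$.

\begin{restatable}{theorem}{thmlong}
\label{thm:long}
Let $0\le b<a\le1$ be constants. If an $(a,b)$-encapsulation exists on $I$, then secure public-key encryption exists on an infinite subset of $I$.
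\end{restatable}

Our next result is the analogue for oblivious transfer. It takes more work, because each party is now also an adversary.

\begin{restatable}{theorem}{thmot}
\label{thm:ot}
Let $p,q,\eps\ge0$ be constants with $p+q+2\eps<1$. If a $(p,q,\eps)$-OT exists on $I$, then secure oblivious transfer exists on an infinite subset of $I$.
\end{restatable}

This threshold is also exact. Let the parties sample $x_0,x_1,c$ uniformly. With probability $p$ they announce $c$ and $x_c$, with probability $q$ they announce $x_0$ and $x_1$, and otherwise the receiver guesses. This is a $(p,q,\eps)$-OT with $p+q+2\eps=1$.

All three theorems hold for uniform algorithms, and also for circuits. For circuits, we can trade the passage to a subset for an arbitrarily slight loss in efficiency.

\begin{restatable}{corollary}{corevery}
\label{cor:every}
Suppose that the hypothesis of Theorem~\ref{thm:bit}, \ref{thm:long}, or \ref{thm:ot} holds for circuits with $I=\N$, and let $g(\kappa)\to\infty$ arbitrarily slowly. Then there is $t(\kappa)\to\infty$ such that for \emph{every} large $\kappa$, the corresponding primitive has an implementation of size at most $s$, for some $s\in[\kappa,\kappa^{g(\kappa)}]$, with error at most $s^{-t(\kappa)}$, against which circuits of size $s^{t(\kappa)}$ have advantage at most $s^{-t(\kappa)}$.
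\end{restatable}

We emphasize what is not claimed. We do not obtain polynomial efficiency and security for all large $\kappa$ simultaneously, and we do not handle inverse-polynomial gaps. Theorem~\ref{thm:hr} achieves both in its smaller range. Also, our constructions are not black-box, since they incorporate the code of attacks on the weak primitive. In particular, they say nothing about the information-theoretic problem, where the weak primitive is an ideal box that leaks only to cheaters.

\subsection{Technical Overview}

\subsubsection{Supersimulators and the Squared Threshold}

The example after Theorem~\ref{thm:hr} has an artificial feature: the eavesdropper receives information that the honest parties do not. In an actual encryption scheme, the eavesdropper sees only the public key and the ciphertext, and the sender sees those too. If some algorithm reads the message on a $\beta$ fraction of ciphertexts, the sender could run it and discard those ciphertexts.

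The difficulty is that the sender has a fixed polynomial running time, and the eavesdropper may then choose a larger one. The regularity lemma of Trevisan, Tulsiani, and Vadhan \cite{TTV09} does not help, because it produces a forecast that costs more than the tests it fools.

Dwork and Tankala \cite{DT25} showed how to get around such barriers by exchanging quantifiers. If the size of the forecast may depend on its target, then there is a \emph{supersimulator}, which fools tests much larger than itself. We use a version that fools tests of every polynomial size. Given an observer and a hidden quantity $z\in[-1,1]$, it provides an efficient forecast $h$ with
\[
    \bigl\lvert\E[f\cdot(z-h)]\bigr\rvert\le\eta
\]
for all efficient bounded tests $f$, where $\eta$ is any constant of our choice.

\subsubsection{Filtering Ciphertexts}

Let $z$ be the encrypted sign, and let $h$ be the eavesdropper's supersimulator for it. Our sender computes $h$ and keeps the ciphertext with probability $(1-zh)/2$, which favors ciphertexts on which the forecast is wrong. For any guess $f$, the advantage contributed by the surviving ciphertexts is
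\[
    \E\bigl[fz\cdot(1-zh)/2\bigr]=\E[f\cdot(z-h)]/2.
\]
For an eavesdropper, this is at most $\eta/2$. On the other hand, $\E\abs{h}\le\beta+\eta$, because the sign of $h$ is itself an attack. So the receiver retains advantage at least $(\alpha-\beta-\eta)/2$. Once $\eta$ is small enough, Theorem~\ref{thm:hr} applies. For long messages, we add a Goldreich--Levin argument.

\subsubsection{Simulating the Simulator}

For oblivious transfer, neither party sees the other's view, so neither can run the other's attack. Instead, we apply the supersimulator lemma twice, with the roles exchanged.

\paragraph{Step 1: Two Forecasts} For a sign $x$ held by the sender, let $s$ be the receiver's supersimulator for $x$. Then, let $s'$ be the sender's supersimulator for $s$.

\paragraph{Step 2: If They Agree} If $s'\approx s$ for both $x=x_0$ and $x=x_1$, the sender knows how much the receiver knows about each sign. She guesses that $c$ indexes the better known one. This gives $p+q+2\eps\ge1-o(1)$.

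\paragraph{Step 3: If They Disagree} Otherwise, $\E[s'^2]$ is noticeably smaller than $\E[s^2]$. The receiver rounds $s$ to a sign, which is correlated with $x$. Multiplying many such pairs, half of them with the roles exchanged, gives two signs whose correlation is much larger than either party's information about whether they are equal. We convert such signs into OT with arbitrarily small constant errors.

\subsection{Related Work}

\paragraph{Supersimulators} We follow the formulation of \cite{DT25}, who trace the lemma to outcome indistinguishability \cite{DKRRY21}. We also borrow their oracle simulation lemma, and their strategy of simulating twice with the roles switched. Their applications concern property testing and product distributions.

The closest cryptographic work is that of Haitner, Nissim, Omri, Shaltiel, and Silbak \cite{HNOSS18}. They construct forecasters that are nearly optimal against all polynomial-time competitors on an infinite set, and our Lemma~\ref{thm:super} uses their nested-subsequence argument. They show that a protocol with one-bit outputs either looks uncorrelated given its transcript or yields infinitely-often key agreement. Key agreement is not known to imply either public-key encryption or oblivious transfer.

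\paragraph{Hardcore Measures} Our filter is the measure that \cite{TTV09} use to derive Impagliazzo's hardcore lemma \cite{Imp95}. Hardcore sets ordinarily appear only in the \emph{analysis} of an amplifier, as in \cite{Hol05,HR05,Wul07}. The point here is that a supersimulator lets the honest sender sample from one.

\paragraph{Oblivious Transfer from Noise} The ingredients of Step 3 are classical. Multiplication and repetition drive polarization \cite{SV03} and advantage distillation \cite{Mau93}, and creating erasures from repeated bits is due to Cr\'epeau and Kilian \cite{CK88}. Related protocols for channels with small leakage appear in \cite{Wul09,HMSS19}. For fixed finite correlations, it is known that OT is possible when one party's posterior is not determined by the other's data \cite{CMW04,WW04}. Theorem~\ref{thm:dichotomy} is a computational counterpart for exponentially large views.

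\subsection{Paper Organization}

Section~\ref{sec:prelim} gives definitions and the results we cite. Section~\ref{sec:pke} proves Theorems~\ref{thm:bit} and~\ref{thm:long}, Section~\ref{sec:ot} proves Theorem~\ref{thm:ot}, and Section~\ref{sec:every} proves Corollary~\ref{cor:every}. Appendix~\ref{sec:super} constructs the supersimulators.

\section{Preliminaries}
\label{sec:prelim}

All algorithms receive $1^\kappa$, which we suppress. \emph{Efficient} means either probabilistic polynomial time or polynomial circuit size, with the same reading for honest parties and adversaries. The letters $I,J$ denote infinite subsets of $\N$. A statement holds \emph{on $I$} if it holds for all but finitely many $\kappa\in I$, where the exceptions may depend on the adversary or test in question. Constants never depend on $\kappa$. We set $\sgn(0)=1$.

\paragraph{Encryption} An \emph{$(\alpha,\beta)$-scheme on $I$} consists of efficient algorithms that generate keys $(\pk,\sk)$, encrypt a sign $\mu$ as $\ct$ using $\pk$, and decrypt using $\sk$. For uniform $\mu$, decryption has advantage at least $\alpha$ on $I$, and every efficient algorithm given $(\pk,\ct)$ has advantage at most $\beta$ on $I$. The scheme is \emph{secure on $I$} if the decryption error and the advantage of every efficient adversary are negligible for $\kappa\in I$.

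In an \emph{$(a,b)$-encapsulation on $I$}, the sender instead uses $\pk$ to sample a pair $(\ct,m)$ with $m\in\{0,1\}^{\ell}$, for some polynomially bounded $\ell=\ell(\kappa)$. Decryption outputs $m'\in\{0,1\}^\ell$ with $\Pr[m'=m]\ge a$ on $I$. Every efficient algorithm given $(\pk,\ct)$ outputs $m$ with probability at most $b$ on $I$.

\paragraph{Oblivious Transfer} We use the semi-honest model, in which a party's \emph{view} consists of its coins and the messages of an honest execution. A \emph{$(p,q,\eps)$-OT on $I$} is an efficient protocol without inputs in which the sender outputs signs $x_0,x_1$, the receiver outputs $c\in\{0,1\}$ and a sign $y$, and the following hold on $I$:
\begin{itemize}
    \item $\Pr[y\ne x_c]\le\eps$;
    \item every efficient guess for $(-1)^c$ from the sender's view has advantage at most $p$;
    \item every efficient guess for $x_{1-c}$ from the receiver's view has advantage at most $q$.
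\end{itemize}
It is \emph{secure on $I$} if the error and all such advantages are negligible for $\kappa\in I$. This randomized form of OT is equivalent to the form with inputs \cite{Bea95}.

\paragraph{Known Amplification} Our last step will always be one of the following results.

\begin{lemma}[\cite{HR05,Wul07}]
\label{thm:known}
\leavevmode
\begin{enumerate}[(a)]
    \item For constants with $\alpha^2>\beta$, an $(\alpha,\beta)$-scheme on $I$ yields secure encryption on $I$.
    \item There is an absolute constant $\zeta\in(0,1)$ such that a $(\zeta,\zeta,\zeta)$-OT on $I$ yields secure OT on $I$.
\end{enumerate}
\end{lemma}

The sources state these results for $I=\N$. Their proofs are black-box reductions that treat each security parameter separately, so they apply to any $I$ and to both notions of efficiency. In \cite{Wul07}, adversaries are also told whether $y=x_c$. This changes an advantage by at most $2\eps$, which the choice of $\zeta$ absorbs. Since our definition asks for less than his, Theorem~\ref{thm:ot} covers his definition too.

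\paragraph{Fourier Coefficients} For $r,u\in\{0,1\}^\ell$, let $\chi_r(u)=(-1)^{\langle r,u\rangle}$. For $F:\{0,1\}^\ell\to[-1,1]$, let $\widehat F(u)=\E_r[F(r)\chi_r(u)]$.

\begin{lemma}[\cite{GL89,KM93}]
\label{thm:gl}
For every constant $\eta>0$, there is an algorithm with oracle access to $F$ that runs in time $\mathrm{poly}(\ell)$ and, with probability at least $1-\eta$, outputs $u\in\{0,1\}^\ell$ and $\tau\in\{\pm1\}$ such that $\tau\widehat F(u)\ge\max_{u'}\abs{\widehat F(u')}-\eta$.
\end{lemma}

This follows from the usual statement by listing the coefficients of magnitude at least $\eta/2$, adding an arbitrary string to the list, and estimating each listed coefficient to within $\eta/4$.

\paragraph{Supersimulators} Consider a party with a view in some experiment. We give the party an infinite private \emph{tape} of random bits, independent of the experiment. An \emph{observable} of the party is a random variable that is computed efficiently and deterministically from the view and the tape, and that takes values in a finite subset of $[-1,1]$ not depending on $\kappa$. An observable reads only polynomially many tape bits, so fresh bits are always available. In particular, the guess of any efficient randomized adversary is an observable.

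\begin{definition}[Supersimulator]
Let $z\in[-1,1]$ be a random variable. An observable $h$ with dyadic rational values is the party's \emph{$\eta$-supersimulator for $z$ on $I$} if every observable $f$ of the same party satisfies
\[
    \bigl\lvert\E[f\cdot(z-h)]\bigr\rvert\le\eta\qquad\text{on }I.
\]
\end{definition}

The test $f$ may compute $h$ and may run for any polynomial time. The property is inherited by infinite subsets of $I$. Dyadic values ensure that a sign with mean $h$ can be sampled exactly.

\begin{restatable}[Supersimulators]{lemma}{thmsuper}
\label{thm:super}
For every party, random variable $z\in[-1,1]$, infinite set $I$, and constant $\eta\in\{1/2,1/4,\ldots\}$, the party has an $\eta$-supersimulator for $z$ on some infinite $J\subseteq I$.
\end{restatable}

The next lemma is the oracle simulation lemma of \cite{DT25}, adapted to our setting.

\begin{lemma}[Oracle Simulation]
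\label{thm:oracle}
Consider a constant number $n$ of independent experiments. In the $i$th, suppose that a party's view, any polynomial prefix of its tape, and a sign $e_i$ can be sampled together efficiently, and let $w_i$ be the party's $\eta$-supersimulator for $e_i$ on $I$. Given all views and tapes, let $\tilde e_1,\ldots,\tilde e_n$ be independent signs with means $w_1,\ldots,w_n$. Let $T$ be an efficient randomized algorithm with outputs in $\{-1,0,1\}$ that reads the views, the tapes, and $n$ signs. Then replacing $(e_i)$ by $(\tilde e_i)$ changes $\E[T]$ by at most $n\eta$ on $I$.
\end{lemma}

\begin{proof}
Replace the signs one at a time. Let $T_i(t)$ be the output when the $i$th sign is $t$, the earlier signs have been replaced, and the later ones have not. As a function of $t\in\{\pm1\}$, it is affine with slope $f_i=(T_i(1)-T_i(-1))/2$. So the $i$th replacement changes the expectation by $\E[f_i\cdot(e_i-w_i)]$. The party in the $i$th experiment can sample the other experiments, their signs, and the coins of $T$ from fresh tape bits. Thus $f_i$ may be taken to be one of its observables, and the change has magnitude at most $\eta$ on $I$.
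\end{proof}

\section{Amplifying Encryption}
\label{sec:pke}

In this section, we prove Theorem~\ref{thm:long} and deduce Theorem~\ref{thm:bit}. Fix an $(a,b)$-encapsulation on $I$. Sample $(\pk,\sk)$, $(\ct,m)$, and $m'$ as in its definition, along with an independent uniform $r\in\{0,1\}^\ell$. Put
\[
    z=\chi_r(m),\qquad d=\chi_r(m').
\]
The eavesdropper's view is $(\pk,\ct,r)$. Let $h$ be her $\eta$-supersimulator for $z$ on an infinite $J\subseteq I$, as provided by Lemma~\ref{thm:super}. We will choose $\eta$ at the end, as a function of $a$ and $b$ only.

\subsection{The Receiver Beats the Supersimulator}

The eavesdropper cannot correlate with the residual $z-h$. We first show that the receiver can.

\begin{lemma}[Residual Advantage]
\label{thm:residual}
We have $\E[d\cdot(z-h)]\ge a-b-4\eta$ on $J$.
\end{lemma}

\begin{proof}
For fixed $\pk$, $\ct$, and tape, regard $h$ as a function of $r$, and let $\Lambda=\max_u\abs{\widehat h(u)}$. Since $r$ is independent of everything else,
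\begin{equation}
\label{eq:residual}
    \E[d\cdot(z-h)]=\Pr[m'=m]-\E\bigl[\widehat h(m')\bigr]\ge a-\E[\Lambda]\qquad\text{on }J.
\end{equation}
To bound $\E[\Lambda]$, run the algorithm of Lemma~\ref{thm:gl} on this function, using fresh tape bits, and let $(u,\tau)$ be its output. Even when the algorithm fails, $\tau\widehat h(u)\ge\Lambda-2$. Therefore,
\[
    \E\bigl[\tau\widehat h(u)\bigr]\ge\E[\Lambda]-3\eta.
\]
The pair $(u,\tau)$ is computed efficiently from $\pk$, $\ct$, and the tape, without using the actual value of $r$. Hence $f=\tau\chi_r(u)$ is an observable of the eavesdropper, and on $J$,
\[
    \E\bigl[\tau\widehat h(u)\bigr]=\E[fh]\le\E[fz]+\eta=\E\bigl[\tau\mathbf 1[u=m]\bigr]+\eta\le b+\eta.
\]
The last step holds because $u$ is an efficient guess for $m$. Thus $\E[\Lambda]\le b+4\eta$ on $J$, and \eqref{eq:residual} completes the proof.
\end{proof}

\subsection{Filtering}

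We now define a new scheme with the same keys. To encrypt a sign $\mu$, the sender samples $(\ct,m)$ and $r$, computes $z$, and evaluates $h$ on $(\pk,\ct,r)$ with a fresh tape. With probability $(1-zh)/2$, she outputs $(\ct,r,t)$, where $t=z\mu$. Otherwise, she outputs $\bot$. The receiver decrypts $(\ct,r,t)$ as $td$, and decrypts $\bot$ as a random sign. All of these algorithms are efficient.

\begin{lemma}[Filtering]
\label{thm:filter}
The new scheme is a $\bigl((a-b-4\eta)/2,\ \eta/2\bigr)$-scheme on $J$.
\end{lemma}

\begin{proof}
Let $\mu$ be uniform. The keys and the decision to output $\bot$ are independent of $\mu$, so executions that output $\bot$ contribute nothing to any advantage. Moreover, $t=z\mu$ is uniform and independent of the keys, $\ct$, $m$, $r$, and the tape.

Let $G$ be any guess for $\mu$ computed from the keys, $(\ct,r,t)$, and independent coins. Using $\mu=zt$ and $z^2=1$, its advantage is
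\[
    \E\Bigl[Gzt\cdot\frac{1-zh}{2}\Bigr]=\frac12\E\bigl[Gt\cdot(z-h)\bigr].
\]
For the receiver, $Gt=d$, and Lemma~\ref{thm:residual} applies. For an efficient adversary without the secret key, $Gt$ is an observable of the eavesdropper, who can draw $t$ and the adversary's coins from fresh tape bits. So its advantage is at most $\eta/2$ on $J$.
\end{proof}

\thmlong*

\begin{proof}
Choose $\eta\le(a-b)^2/16$. By Lemma~\ref{thm:filter}, there is an $(\alpha',\beta')$-scheme on $J$ with $\alpha'=(a-b)/4$ and $\beta'=\eta/2$. Since $\alpha'^2\ge\eta>\beta'$, Lemma~\ref{thm:known}(a) applies.
\end{proof}

\thmbit*

\begin{proof}
Encrypting a uniform bit gives a $\bigl(\frac{1+\alpha}2,\frac{1+\beta}2\bigr)$-encapsulation with $\ell=1$. Apply Theorem~\ref{thm:long}.
\end{proof}

\section{Amplifying Oblivious Transfer}
\label{sec:ot}

In this section, we prove Theorem~\ref{thm:ot}. Section~\ref{sec:signs} gives an information-theoretic protocol for OT from weakly correlated signs. Section~\ref{sec:twice} shows that two disagreeing supersimulators supply such signs. Section~\ref{sec:attack} shows that for a nontrivial weak OT, the supersimulators cannot agree.

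\subsection{Oblivious Transfer from Correlated Signs}
\label{sec:signs}

Suppose that the parties can draw independent \emph{units}. In each unit, the sender gets a view containing a sign $u$, and the receiver gets a view containing a sign $v$. We call $e=uv$ the \emph{label} of the unit. The following protocol has parameters $N,R\in\N$ and uses only the signs.

An \emph{attempt} uses two rows $j\in\{0,1\}$ of $2N$ units each, with signs $u_{j,i},v_{j,i}$ and labels $e_{j,i}$. Call a row \emph{constant} if all of its labels are equal. Call it \emph{split} if its first $N$ labels are equal to each other and opposite to each of its last $N$ labels.
\begin{enumerate}
    \item The sender announces $u_{j,1}u_{j,i}$ for all $j,i$. From these, the receiver computes all products $e_{j,1}e_{j,i}$.
    \item The receiver draws a fresh uniform $c\in\{0,1\}$. He announces success if row $c$ is constant and row $1-c$ is split, and announces failure otherwise.
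    \item On success, the sender outputs $x_0=u_{0,1}$ and $x_1=u_{1,1}$, and the receiver outputs $c$ and $y=v_{c,1}$.
\end{enumerate}
The parties make up to $R$ independent attempts and stop at the first success. If there is none, they output fresh uniform values.

\begin{lemma}[Correlated Signs]
\label{thm:signs}
Fix one of the two parties. Let $w$ be the conditional mean of a unit's label given that party's view of the unit, and let $\rho=\E[w]$. Suppose that $0<\rho\le1/2$, $N\rho\ge K$, and $R\ge K\cdot4^{4N}$. Then $\Pr[y\ne x_c]\le2e^{-K}$. Moreover, even with unbounded computation, that party guesses the value that should be hidden from it with advantage at most $\sqrt{8N\E[w^2]}$.
\end{lemma}

\begin{proof}
Labels equal $\pm1$ with probabilities $\pi_\pm=(1\pm\rho)/2\ge1/4$. So an attempt succeeds with probability at least $4^{-4N}$, and all attempts fail with probability at most $e^{-K}$. In that case, every guess has advantage zero. Otherwise, the first successful attempt is distributed as one attempt conditioned on success, independently of the failures before it. It suffices to analyze such an attempt.

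\paragraph{Correctness} We have $y\ne x_c$ exactly when all labels in row $c$ are $-1$. This has conditional probability at most $(\pi_-/\pi_+)^{2N}\le e^{-4\rho N}\le e^{-K}$.

\paragraph{Labels Are Hidden} Let $\nu_\pm$ be the law of the party's view of a unit given that the label is $\pm1$. By Bayes' rule, $\nu_\pm$ has density $(1\pm w)/(1\pm\rho)$ with respect to the unconditional law. The Bhattacharyya coefficient of $\nu_+$ and $\nu_-$ is therefore
\[
    \frac{\E\bigl[\sqrt{1-w^2}\bigr]}{\sqrt{1-\rho^2}}\ge1-\E[w^2].
\]
This coefficient is multiplicative over independent units. So for any two assignments of all $4N$ labels, the conditional laws of the party's unit views have coefficient $B\ge1-4N\E[w^2]$. Their total variation distance is at most
\begin{equation}
\label{eq:tv}
    \sqrt{1-B^2}\le\sqrt{2(1-B)}\le\sqrt{8N\E[w^2]}.
\end{equation}

\paragraph{If the Party Is the Sender} Her announcements are functions of her unit views. By symmetry, $c$ is uniform given success. Given success and either value of $c$, her unit views follow a mixture of the conditional laws just considered. So \eqref{eq:tv} bounds her advantage in guessing $c$.

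\paragraph{If the Party Is the Receiver} Condition on success, on $c$, and on the labels of row $c$. The sender's announcements are now determined by the receiver's own signs. Row $1-c$ has one of two label patterns, each of prior probability $(\pi_+\pi_-)^N$, and these have opposite values of $e_{1-c,1}$. So $e_{1-c,1}$ is uniform, and \eqref{eq:tv} bounds his advantage in guessing it. Since he knows $v_{1-c,1}$, the same bound holds for $x_{1-c}=v_{1-c,1}e_{1-c,1}$.
\end{proof}

\subsection{Simulating the Simulator}
\label{sec:twice}

The next theorem says that, unless OT exists, each party can tell what the other knows about a sign that she holds.

\begin{theorem}
\label{thm:dichotomy}
Consider an efficient protocol between $A$ and $B$ in which $A$ outputs a sign $x$. For every infinite $I$ and constant $\delta\in(0,1)$, at least one of the following holds:
\begin{enumerate}[(a)]
    \item secure OT exists on an infinite subset of $I$;
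    \item on some infinite $J\subseteq I$, party $B$ has a $\delta$-supersimulator $s$ for $x$, and party $A$ has a dyadic-valued observable $s'$ with $\E[(s-s')^2]\le\delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
The precision of the supersimulators must be small compared to the number of executions that we use. We therefore fix all constants first.

\paragraph{Step 1: Choosing the Constants}
Let $\zeta$ be as in Lemma~\ref{thm:known}(b). Choose $K\in\N$ with $2e^{-K}\le\zeta/2$. Then choose $k\in\N$ so that $\gamma=2(1-\delta/2)^k$ satisfies $8\gamma(K+1)\le\zeta^2/4$. In particular, $\gamma\le1/2$. Put
\[
    \rho_0=\tfrac12(\delta/2)^{2k},\qquad N_0=\lceil K/\rho_0\rceil,\qquad n_0=8kN_0K\cdot4^{4N_0}.
\]
Finally, let $\eta$ be a power of $1/2$ with $\eta\le\min\{\delta/4,\ \rho_0/(2k),\ \zeta/(2n_0)\}$.

\paragraph{Step 2: Constructing Two Supersimulators}
By Lemma~\ref{thm:super}, $B$ has an $\eta$-supersimulator $s$ for $x$ on an infinite subset of $I$. By the same lemma, $A$ has an $\eta$-supersimulator $s'$ for $s$ on a further infinite subset. If $\E[(s-s')^2]\le\delta$ for infinitely many $\kappa$ in that subset, then (b) holds. So we may fix an infinite set $J$ on which both are supersimulators and $\E[(s-s')^2]>\delta$. All estimates below hold on $J$.

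Write $\sigma=\E[s^2]$ and $\sigma'=\E[s'^2]$. Since $s'$ is an observable of $A$,
\[
    \sigma-\sigma'=\E[(s-s')^2]+2\E[s'\cdot(s-s')]\ge\delta-2\eta\ge\delta/2.
\]
As $\sigma\le1$, we obtain
\begin{equation}
\label{eq:gap}
    \sigma\ge\delta/2\qquad\text{and}\qquad\sigma'\le(1-\delta/2)\sigma.
\end{equation}

Let $B$ use fresh tape bits to draw a sign $z$ with mean $s$. Call $x$ the sign of $A$, call $z$ the sign of $B$, and call $xz$ the label of the execution. We claim that
\[
    w_A=xs'\qquad\text{and}\qquad w_B=zs
\]
are $\eta$-supersimulators for $xz$, for $A$ and $B$ respectively. Indeed, if $f$ is an observable of $B$, then so is $fz$, and $\E[f\cdot(xz-w_B)]=\E[fz\cdot(x-s)]$. If $f$ is an observable of $A$, then so is $fx$, and averaging over the bits used to draw $z$ gives $\E[f\cdot(xz-w_A)]=\E[fx\cdot(s-s')]$. This proves the claim.

Taking $f=1$ shows that $\E[w_A]$ and $\E[w_B]$ are both within $\eta$ of $\E[xz]$. Thus,
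\begin{equation}
\label{eq:moments}
    \E[w_B]=\sigma,\qquad\bigl\lvert\E[w_A]-\sigma\bigr\rvert\le2\eta,\qquad\E[w_B^2]=\sigma,\qquad\E[w_A^2]=\sigma'.
\end{equation}

\paragraph{Step 3: Forming Units}
A unit consists of $2k$ independent executions. The OT sender plays $A$ in $k$ of them and plays $B$ in the other $k$. Each party's sign for the unit is the product of its $2k$ signs. So the label of the unit is the product of the $2k$ labels.

Fix either party $P$, and define its \emph{modeled world} as follows. Keep the views and tapes of $P$. Independently for each execution, redraw the label with mean $w_A$ or $w_B$, according to the role that $P$ plays. Define the other party's sign to be the sign of $P$ times this label.

In the modeled world, the conditional mean $w$ of a unit's label given the views and tapes of $P$ is a product of $k$ independent copies of $w_A$ and $k$ independent copies of $w_B$. Its law is the same for both choices of $P$. By \eqref{eq:moments}, its mean $\rho=(\sigma\E[w_A])^k$ satisfies
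\[
    \abs{\rho-\sigma^{2k}}\le2k\eta\le\rho_0\le\sigma^{2k}/2.
\]
Combining this with \eqref{eq:gap} gives
\[
    \rho\ge\sigma^{2k}/2\ge\rho_0\qquad\text{and}\qquad\E[w^2]=(\sigma\sigma')^k\le(1-\delta/2)^k\sigma^{2k}\le\gamma\rho.
\]
Since $\rho^2\le\E[w^2]$, we also have $\rho\le\gamma\le1/2$.

\paragraph{Step 4: Running the Protocol}
The integer $N=\lceil K/\rho\rceil$ may depend on $\kappa$, but it is at most $N_0$. Shrink $J$ to an infinite subset on which $N$ is constant. Run the protocol of Section~\ref{sec:signs} on our units, with this $N$ and with $R=K\cdot4^{4N}$. It uses at most $8kNR\le n_0$ executions, so it is efficient.

In the modeled world of $P$, Lemma~\ref{thm:signs} bounds the error by $\zeta/2$. Since $N\rho\le K+1$, it bounds the advantage of $P$ by
\[
    \sqrt{8N\E[w^2]}\le\sqrt{8\gamma(K+1)}\le\zeta/2.
\]

It remains to return to the real world. The announcements and outputs of \emph{both} parties are efficient functions of the views and tapes of $P$, the labels, and independent coins. This is because the other party uses only its signs, and each of those is a sign of $P$ times a label. Hence the error probability, and the advantage of any efficient guess by $P$, are expectations of the form covered by Lemma~\ref{thm:oracle}. They differ between the real and modeled worlds by at most $n_0\eta\le\zeta/2$ on $J$.

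Applying this to both choices of $P$ shows that the protocol is a $(\zeta,\zeta,\zeta)$-OT on $J$. By Lemma~\ref{thm:known}(b), conclusion (a) holds.
\end{proof}

\subsection{Guessing the Choice Bit}
\label{sec:attack}

\thmot*

\begin{proof}
Choose $\delta\in(0,1)$ with $4\delta+2\sqrt\delta<1-p-q-2\eps$, and suppose that secure OT exists on no infinite subset of $I$. Let $A$ be the sender of the weak OT and $B$ the receiver. Apply Theorem~\ref{thm:dichotomy} to $x_0$, and then to $x_1$ within the resulting subset. We obtain an infinite $J\subseteq I$ on which, for both $i\in\{0,1\}$, the receiver has a $\delta$-supersimulator $s_i$ for $x_i$, and the sender has an observable $s_i'$ with $\E\abs{s_i-s_i'}\le\sqrt\delta$. All estimates below hold on $J$.

First, the receiver's observables include $y\cdot\mathbf 1[c=i]$ for each $i$. By correctness,
\begin{equation}
\label{eq:correct}
    1-2\eps\le\E[yx_c]\le\E[ys_c]+2\delta\le\E\abs{s_c}+2\delta.
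\end{equation}
Next, the receiver can guess $x_{1-c}$ by $\sgn(s_{1-c})$. His observables include $\sgn(s_i)\cdot\mathbf 1[c\ne i]$ for each $i$, so
\begin{equation}
\label{eq:receiver}
    q\ge\E\bigl[\sgn(s_{1-c})\,x_{1-c}\bigr]\ge\E\abs{s_{1-c}}-2\delta.
\end{equation}
Finally, the sender can guess $(-1)^c$ by a random sign with mean $\abs{s_0'}-\abs{s_1'}$. Therefore,
\begin{equation}
\label{eq:sender}
    p\ge\E\bigl[\abs{s'_c}-\abs{s'_{1-c}}\bigr]\ge\E\abs{s_c}-\E\abs{s_{1-c}}-2\sqrt\delta.
\end{equation}
Together, \eqref{eq:correct}, \eqref{eq:receiver}, and \eqref{eq:sender} give $p+q+2\eps\ge1-4\delta-2\sqrt\delta$, contradicting the choice of $\delta$.
\end{proof}

\section{Every Security Parameter}
\label{sec:every}

Our theorems find a good subset inside \emph{every} infinite set. For circuits, this gives a statement about all large $\kappa$.

\corevery*

\begin{proof}
Call an implementation \emph{$(s,t)$-secure} if it has size at most $s$, its error is at most $s^{-t}$, and circuits of size $s^t$ have advantage at most $s^{-t}$ against it. Let $t(\kappa)$ be the largest integer $t\le\kappa$ such that an $(s,t)$-secure implementation exists for some $s\in[\kappa,\kappa^{g(\kappa)}]$, or $0$ if there is none.

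Suppose that $t(\kappa)<t_0$ on an infinite set $I$, for some constant $t_0\in\N$. The relevant theorem gives a family of size at most $\kappa^C$, for a constant $C\ge1$, that is secure on an infinite $J\subseteq I$. For all large $\kappa\in J$, this family is $(\kappa^C,t_0)$-secure. Otherwise, either its error or the advantage of the best circuits of size $\kappa^{Ct_0}$ would be non-negligible on $J$. Since eventually $C\le g(\kappa)$ and $t_0\le\kappa$, this contradicts the choice of $I$. Hence $t(\kappa)\to\infty$.
\end{proof}

\appendix

\section{Construction of Supersimulators}
\label{sec:super}

For completeness, we prove the version of the lemma that we used. The proof combines the boosting argument of \cite{TTV09,DKRRY21,DT25} with the nested subsequences of \cite{HNOSS18}.

\thmsuper*

\begin{proof}
Start with $h_0=0$ and $I_0=I$. Given $h_j$ and $I_j$, suppose that some $\{\pm1\}$-valued observable $f$ satisfies $\E[f\cdot(z-h_j)]>\eta$ for infinitely many $\kappa\in I_j$. Let $I_{j+1}$ be the set of those $\kappa$, and let $h_{j+1}$ be the projection of $h_j+\eta f$ onto $[-1,1]$. This is again an observable, and its values are multiples of $\eta$. Projection cannot increase the distance to $z$, so for every $\kappa\in I_{j+1}$,
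\[
    \E[(z-h_{j+1})^2]\le\E[(z-h_j)^2]-2\eta\E[f\cdot(z-h_j)]+\eta^2<\E[(z-h_j)^2]-\eta^2.
\]
The sets $I_j$ are nested and $\E[z^2]\le1$, so the process stops after at most $1/\eta^2$ steps. Let $h$ and $J$ be the final observable and set. Since the number of steps is constant, $h$ is efficient.

Observables are closed under negation. Thus, every $\{\pm1\}$-valued observable $f$ satisfies $\abs{\E[f\cdot(z-h)]}\le\eta$ on $J$. A general observable $f$ has a fixed finite range, so the identity
\[
    f=\frac12\int_{-1}^1\sgn(f-t)\,dt
\]
writes it as a fixed convex combination of finitely many $\{\pm1\}$-valued observables. The same bound follows for $f$.
\end{proof}

\end{document}
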